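\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\U}{\mathbb U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}

\title{Gaussian fluctuations for random periodic hives}
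\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniformly distributed real Knutson--Tao hives with periodic Hessian, and the reflected Brownian motion in the polytope of such hives. For every non-degenerate average Hessian, we prove that the rescaled fluctuations converge to a Gaussian field of membrane type, with covariance determined by the surface tension, and that the dynamics converges to a linear SPDE of fourth order. Following Zambotti, we use log-concavity to reduce the dynamical statement to the static one. The static one rests on the recent solution of the Kannan--Lov\'asz--Simonovits conjecture and on a uniqueness theorem for the linear response of the hive.
\\ \\
2020 \textit{Mathematics Subject Classification: 60K35; 60F05; 60H15; 52A23}
\end{abstract}

\keywords{Hives; equilibrium fluctuations; log-concave measures; reflected Brownian motion; membrane model}

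\maketitle

\section{Introduction}

A hive is a function on the triangular lattice which is concave across every unit rhombus. We are interested in the fluctuations of a random hive with periodic Hessian. We identify the lattice with $\Z^2$, with directions
\[
\omega_1=(1,0),\qquad \omega_2=(0,1),\qquad \omega_3=(-1,-1).
\]
For $\{i,j,k\}=\{1,2,3\}$, the rhombus $e=(v,i)$ with base $v$ and type $i$ has the four vertices which appear in
\[
(Dh)_e=D_ih(v):=h(v)+h(v+\omega_j+\omega_k)-h(v+\omega_j)-h(v+\omega_k).
\]
Let $\cR_N$ be the set of rhombi of $\T_N:=(\Z/N\Z)^2$. A vector $q\in\R^3$ is identified with the \emph{constant field} $q_{(v,i)}:=q_i$. Subtracting a quadratic polynomial from a hive whose Hessian is $N$-periodic with average $s\in(0,\infty)^3$, one obtains a point of the polytope
\[
P_N(s):=\Big\{h\in\R^{\T_N}:\ \sum_v h(v)=0,\quad s+Dh\ge0\Big\}.
\]
The \emph{random periodic hive} is a uniform point of $P_N(s)$. By \cite{N1}, see also \cite{NS}, the \emph{surface tension}
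\begin{equation}\label{sigma}
\sigma(s):=\lim_{N\to\infty}\sigma_N(s),\qquad \sigma_N(s):=-N^{-2}\log\operatorname{vol}P_N(s),
\end{equation}
exists and is finite on $(0,\infty)^3$, and $\sigma_N$ and $\sigma$ are convex.

The natural reversible dynamics is the normally reflected Brownian motion
\begin{equation}\label{sde}
dh_t=D^T dl_t+\sqrt2\,dW^N_t,\qquad h_t\in P_N(s).
\end{equation}
Here $W^N$ is a standard Brownian motion in the hyperplane $\{\sum_v h(v)=0\}$. Each $l_t(e)$, $e\in\cR_N$, is continuous and non-decreasing, and grows only when $(s+Dh_t)_e=0$.

\subsection{The main results}
Let $\T:=(\R/\Z)^2$ and let $H$ be the subspace of $L^2(\T)$ of functions with mean zero. We set
\[
\Lambda_Nh(\theta):=\frac1N\,h(\lfloor N\theta\rfloor),\qquad \Phi^N_t:=\Lambda_N h_{N^4t}.
\]
We denote by $\widetilde\Lambda_Nh$ the function which has the same values at the points $v/N$ and is affine on the rescaled lattice triangles. Let
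\[
\cD_i:=\partial_{\omega_j}\partial_{\omega_k},\qquad
L:=\sum_{i,j=1}^3A_{ij}\,\cD_i\cD_j,\qquad A:=\Hess\sigma(s).
\]
We check in Proposition \ref{tension} that $A$ exists and is positive definite. Hence $L$ is elliptic of order four, and there is a centered Gaussian measure $\gamma$ on $H$ with covariance $L^{-1}$. It is the invariant measure of
\begin{equation}\label{spde}
du_t=-Lu_t\,dt+\sqrt2\,dW_t,
\end{equation}
where $W$ is a cylindrical Wiener process in $H$. By convergence in law in $C([a,b];H_w)$ we mean convergence in law in $C([a,b];\R^m)$ of the scalar products with any $m$ given elements of $H$.

\begin{theorem}\label{main}
Let $s\in(0,\infty)^3$ and let the initial conditions in $P_N(s)$ satisfy $\Phi^N_0\to u_0$ in $H$. Then for all $0<\varepsilon\le T<\infty$ the process $\Phi^N$ converges in law in $C([\varepsilon,T];H_w)$ to the solution of \eqref{spde} started at $u_0$.
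\end{theorem}

\begin{theorem}\label{static}
Let $s\in(0,\infty)^3$ and let $h$ be uniform in $P_N(s)$. Then the law of $\widetilde\Lambda_Nh$ converges to $\gamma$ weakly in $C(\T)$, and the law of $\Lambda_Nh$ converges to $\gamma$ weakly in $H$.
\end{theorem}

In particular $N^{-1}\max|h|$ converges in law to $\max|u|$, where $u$ has law $\gamma$. The gradient of $h$ gives the displacements of the vertices of the dual honeycomb. With no normalization, it converges as a random distribution to the log-correlated Gaussian field $\nabla u$.

\subsection{A hard constraint of second order}
Hives were introduced by Knutson and Tao \cite{KT1,KT2}. Integer hives count Littlewood--Richardson coefficients, and volumes of hive polytopes give the law of the spectrum of a sum of two unitarily invariant Hermitian matrices.

The periodic model is due to Narayanan \cite{N1}, which is the closest earlier work. He proved that $\max|h|\le N^{7/4+\varepsilon}$ with high probability, under a condition on a subgradient of $\sigma$ which holds if $s_1=s_2\le s_3$. For hives on a triangle, Narayanan and Sheffield \cite{NS} obtained a large deviation principle in terms of $\sigma$, and bounds on $\sigma$ are given in \cite{GN}. With GUE boundary data, Narayanan, Sheffield and Tao \cite{NST} showed that the fluctuations are $o(N^2)$, and the limit shape was obtained in \cite{N2}. These works do not give a limit law for the fluctuations, and we know of no earlier one for hives.

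Gaussian limits for gradient models with smooth uniformly convex interactions go back to \cite{NaSp,GOS}. For the membrane model see \cite{CDH} in the Gaussian case and \cite{Th} in the uniformly convex case. The recent preprint \cite{OAI} treats a hard constraint of first order, namely real Lipschitz functions on the triangular lattice. For hives there is no uniform convexity, and the constraint is not stable under pointwise maxima, so the usual comparison arguments are not available.

We follow the idea used by Zambotti \cite{Z} for a conservative interface above a wall. A reflected gradient dynamics is specified by a measure and a scalar product. If the measure is log-concave, then by \cite{ASZ} it is enough to pass to the limit in these two data, and the reflection terms never have to be analyzed. This is valuable for \eqref{sde}, where the whole drift $-Lu$ is created by reflection.

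In \cite{Z} the convergence of the measures comes from the invariance principle for random walks. Here it is Theorem \ref{static}, and it occupies most of the paper. To prove it we keep the measure and change the scalar product, replacing $|h|^2$ with $|Dh|^2$. The new Dirichlet form has a spectral gap uniform in $N$ (section \ref{sec:measure}). We then show that the response of a local function to a macroscopic perturbation is determined by the response of $Dh$ (sections \ref{sec:loc} and \ref{sec:response}). Applied to the pressure on the facets of the polytope, this turns the divergence theorem into Gaussian integration by parts.

Several tools are borrowed. Representing covariances by gradients is the Helffer--Sj\"ostrand method, as in \cite{NaSp,GOS}. Its version for convex bodies, through the Neumann problem, is used by Klartag \cite{Kl}. The Hilbert space of section \ref{sec:response} comes from the theory of the Boltzmann--Gibbs principle \cite{Sp}. Cutting off a stationary field and taking a weak limit is in the spirit of Varadhan \cite{Va}.

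The proof depends on the dimension-free Poincar\'e inequality of the recent preprints \cite{BKL,BK}, stated as Theorem \ref{kls}. It also uses translation invariance, and we make no claim about hives on a triangle or integer hives.

\section{Some general results}

The first result is from \cite{ASZ}. We state a special case of the version in \cite[Section 2]{Z}.

\begin{theorem}[Stability]\label{asz}
Let $H$ be a separable Hilbert space.
\begin{itemize}
\item[(a)] Let $\gamma$ be a log-concave probability measure on $H$ whose support $K$ has a linear subspace $H^0$ as closed affine hull. The form $\int\|\nabla_{H^0}F\|^2d\gamma$, $F\in C^1_b(H^0)$, is closable. Its closure is associated with a unique Markov family $(\bP_x)_{x\in K}$ whose semigroup maps bounded functions to $C_b(K)$.
\item[(b)] Let $\gamma_N$ be such measures, with supports $K_N$ and subspaces $H_N$ carrying the norm of $H$. Suppose that the orthogonal projections on $H_N$ converge strongly to the identity, and that $\gamma_N\to\gamma$ weakly, where $\gamma$ has support $H$. If $x_N\in K_N$ and $x_N\to x$, then $\bP^N_{x_N}\to\bP_x$ weakly in $C([\varepsilon,T];H_w)$ for all $0<\varepsilon\le T<\infty$.
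\end{itemize}
\end{theorem}

The second is the Kannan--Lov\'asz--Simonovits conjecture, proven in \cite[Theorem 1.1]{BKL}; see also \cite{BK}.

\begin{theorem}[Poincar\'e inequality]\label{kls}
There is a universal constant $C_0$ such that every log-concave probability measure on $\R^n$, with covariance matrix $\Sigma$, satisfies $\Var F\le C_0\|\Sigma\|_{\rm op}\,\E|\nabla F|^2$ for all locally Lipschitz $F\in L^2$.
\end{theorem}

We also use the following classical facts, see e.g. \cite{BGVV}.
\begin{itemize}
\item[(L1)] If $X\ge0$ has a log-concave density and mean $m$, then $\bP(X\le tm)\le t$. Indeed $t\mapsto\bP(X>tm)$ is log-concave, equals $1$ at $0$, and is at least $1/e$ at $1$ by Gr\"unbaum's inequality.
\item[(L2)] All $L^p$ norms, $1\le p<\infty$, of a log-concave variable are comparable. A log-concave density on $\R^k$ with covariance at least $c\,{\rm Id}$ is bounded by $C(k,c)$.
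\item[(L3)] Under the uniform measure on a convex body of $\R^n$, the standard deviation of an affine function is at least $c_n$ times its oscillation. If the function is non-negative, its maximum is at most $n+1$ times its mean.
\end{itemize}

Let now $Q$ be a convex polytope with non-empty interior in a Euclidean space, with the uniform probability measure. A vector field in $H^1(Q)$ is \emph{tangent} if its normal trace vanishes. Matrices carry the Hilbert--Schmidt norm.

\begin{lemma}\label{bochner}
Every tangent field $z$ satisfies $\E(\dv z)^2=\E\Tr[(\nabla z)^2]\le\E|\nabla z|^2$. For every $G\in L^2(Q)$ there is a tangent field $g^G$ such that
\begin{equation}\label{hs}
\Cov(G,F)=\E\langle g^G,\nabla F\rangle\quad\forall\,F\in H^1(Q),\qquad \E|\nabla g^G|^2=\Var G.
\end{equation}
\end{lemma}

\begin{proof}
We claim that $\int_Q[\dv z\dv z'-\Tr(\nabla z\nabla z')]=0$ for all tangent $z,z'$. Suppose first that $z'$ is supported in a ball contained in $Q$, or centered on a facet and meeting no other facet. In the second case, extend both fields across the facet, the normal component oddly and the others evenly. The extensions are in $H^1$ and the integrand is even. In both cases the integral over the ball vanishes, by mollification and two integrations by parts.

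Finite sums of such $z'$ are dense among tangent fields. Indeed, radial truncation reduces to bounded fields, these can be cut off near the faces of codimension two, which have zero $H^1$-capacity, and one concludes with a partition of unity. This proves the first assertion.

Since $Q$ is convex, the solution of $-\Delta U=G-\E G$ with Neumann condition is in $H^2(Q)$ by \cite[Theorem 3.2.1.3]{Gr}. Take $g^G:=\nabla U$, whose derivative is symmetric.
\end{proof}

\section{The microscopic dynamics}

Let $T_i$ be the shift by $\omega_i$ and $d_i:=T_i-1$, so that $D_i=d_jd_k$. Since $T_1T_2T_3=1$,
\begin{equation}\label{second}
d_1d_2=D_3,\qquad d_1^2=-T_1D_3-T_1T_2D_2,\qquad d_2^2=-T_2D_3-T_1T_2D_1.
\end{equation}
Thus $Dh$ controls all second differences of $h$, and on $\T_N$ the kernel of $D$ consists of the constants. Moreover $\sum_vD_ih(v)=0$, so the image $\V_N$ of $D$ is orthogonal to the constant fields and $P_N(s)$ is bounded.

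\begin{lemma}\label{micro}
For each $h_0\in P_N(s)$, equation \eqref{sde} has a pathwise unique solution $h$. It is the Markov process which Theorem \ref{asz}(a) associates with the uniform measure on $P_N(s)$ and the norm of $\ell^2(\T_N)$.
\end{lemma}

\begin{proof}
The inward normal cone at $h$ is generated by the vectors $D^T1_e$ with $(s+Dh)_e=0$. So \eqref{sde} is the Skorohod problem in a convex set, which has a unique solution, contracting in the initial condition \cite{Ta}. The closure of the form has domain $H^1(P_N(s))$, and its diffusion solves the same Skorohod problem \cite{BH}. The two semigroups therefore agree almost everywhere, and everywhere by continuity.
\end{proof}

\section{The microscopic invariant measure}\label{sec:measure}

From now on we use the variables $x:=s+Dh$. They are uniformly distributed in
\[
Q_N(s):=(s+\V_N)\cap[0,\infty)^{\cR_N}.
\]
The parameter $s$ ranges in a fixed, arbitrary closed cube $\cS\subset(0,\infty)^3$. Constants do not depend on $N$ or on $s\in\cS$. Each statement holds when $N$ is large in terms of $\cS$ and of the other fixed parameters.

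In this section $Q$ denotes either $Q_N(s)$ or, for a closed segment $I\subset\cS$, the polytope $Q_N(I):=\bigcup_{s\in I}Q_N(s)$. The operators $\nabla$ and $\dv$ refer to the scalar product of $\ell^2(\cR_N)$ on the affine hull of $Q$. The uniform measure is invariant under the shifts $(\tau_yx)_e:=x_{e+y}$, and we write $\tau_yF:=F\circ\tau_y$. Hence $c\le\E x_e\le C$. By (L1) and (L2), $x_e$ has bounded moments and $\bP(x_e\le t)\le Ct$.

Let $B_r:=[-r,r]^2\cap\Z^2$ and let $\cR(r)$ be the set of rhombi with base in $B_r$. A \emph{local function of range $r$} is a function of $(x_e)_{e\in\cR(r)}$. Let $\V(r)$ be the space of restrictions to $\cR(r)$ of the fields $Du$, $u:\Z^2\to\R$. For a box $B$, let $\U(B)$ be the span of $\{D1_v:v\in B\}$, and let $\cF_B$ be the $\sigma$-field generated by $x$ modulo $\U(B)$. Given $\cF_B$, the law of $x$ is uniform on the \emph{fiber} $(x+\U(B))\cap Q$.

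Let $n_i$ be the linear form with $n_i(\omega_i)=0$ and $n_i(\omega_j)=-n_i(\omega_k)=1$. Then $D(-n_i^2/2)$ is the indicator of the rhombi of type $i$. In particular $\V(r)$ contains the constant fields and carries the law of $(x_e)_{e\in\cR(r)}$. Similarly, for $m\in\Z$,
\begin{equation}\label{row}
D(-|n_i-m|/2)\ \text{ is the indicator of the \emph{row} }\{(v,i):n_i(v)=m\}.
\end{equation}
We call a family of rhombi \emph{free} if the forms $u\mapsto(Du)_e$ are linearly independent.

\begin{lemma}\label{density}
If $e_1,\ldots,e_k\in\cR(r)$ are free, then $(x_{e_1},\ldots,x_{e_k})$ has a density bounded by $C_r$. Any three distinct rhombi are free.
\end{lemma}

\begin{proof}
Let $B=B_{r+1}$. With probability at least $1/2$, we have $x_f\ge c_r$ for all rhombi $f$ touching $B$, and then the fiber contains a ball of radius $c_r'$. By (L3), the conditional covariance of $(x_{e_1},\ldots,x_{e_k})$ is bounded below on this event. So is the covariance, and (L2) applies.

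Testing a linear relation between three rhombi on $n_i^2$, we see that the coefficients of each type sum to zero. The rhombi with non-zero coefficient therefore all have the same type. But distinct translates of a non-zero finitely supported form are linearly independent.
\end{proof}

For $e=(v,i)$ we set $B(e):=v+B_{90}$ and $m_e:=\E[x_e\,|\,\cF_{B(e)}]$.

\begin{lemma}\label{negative}
We have $\E\,m_e^{-8}\le C$.
\end{lemma}

\begin{proof}
Let $v=0$ and let $p$ be a quadratic polynomial with $Dp\equiv1$. For $1\le j\le9$, let $\Gamma_j$ be the set of rhombi with vertices both inside and outside $B_{10j}$. The field $D(p1_{B_{10j}})$ equals $1$ at $e$, is non-negative outside $\Gamma_j$, and is at least $-C$ on $\Gamma_j$. We can thus add $c\min_{f\in\Gamma_j}x_f$ times this field to $x$ and remain in the fiber. By (L3),
\[
m_e\ge c\max_{1\le j\le9}\ \min_{f\in\Gamma_j}x_f .
\]
Rhombi taken from different sets $\Gamma_j$ are disjoint, hence free. Lemma \ref{density} and a union bound give $\bP(m_e\le t)\le Ct^9$.
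\end{proof}

The next lemma says that a given facet can usually be reached by a local move.

\begin{lemma}\label{reach}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ with the following property. For each $e$, the set $Q\cap\{x_e=0\}$ is a facet, and there is an event $\Omega_e$ of probability at least $1-\varepsilon$ such that
\[
\E[F^21_{\Omega_e}]\le C_\varepsilon\,\E|\nabla F|^2
\]
for all $F\in H^1(Q)$ vanishing on this facet.
\end{lemma}

\begin{proof}
After a translation, $(D1_0)_e=-1$. The field $D1_0$ is negative exactly at the six rhombi $(-\omega_j,i)$, $j\ne i$, which lie in six different rows. Add to $1_0$ the functions \eqref{row} for the five of these rows which do not contain $e$. We obtain a Lipschitz function $u$ on $\Z^2$ with $(Du)_e=-1$ and $(Du)_f\ge0$ for $f\ne e$.

Fix a smooth $\eta\ge0$ with compact support in $(-1,1)^2$, equal to $1$ on $[-\frac14,\frac14]^2$, and with $\int\eta=1$. Set $\eta_R:=\eta(\cdot/R)$. For large $R$, the field $y:=D(\eta_Ru)$ is supported in $\cR(R)$, and
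\[
y_e=-1,\qquad y_f\ge-C/R\quad(f\ne e).
\]
Let $B=B_{2R}$ and $\bar x:=\E[x\,|\,\cF_B]$. For $f\in\cR(R)$ we have $\bar x_f=\E[m_f\,|\,\cF_B]$, so that $\E\,\bar x_f^{-8}\le C$ by Jensen's inequality. For every $f$, the conditional Markov inequality gives $\bP(\bar x_f\le t)\le2\bP(x_f\le2t)\le Ct$. Let $\Omega_e\in\cF_B$ be the event that
\[
\bar x_e\le R^{1/4},\qquad \bar x_f\ge R^{-1/2}\ \ (f\in\cR(R)),\qquad M^{-1}\le\bar x_f\le M\ \ (f\text{ touching }B).
\]
Its complement has probability at most $C(R^{-1/4}+R^{-2}+R^2/M)$. This is less than $\varepsilon$ if we take first $R$ and then $M$ large.

On $\Omega_e$, the point $x^*:=\bar x+\bar x_ey$ has $x^*_e=0$, and $x^*_f\ge\min(R^{-1/2}/2,M^{-1})$ for all other $f$ touching $B$. The fiber thus contains a half-ball of radius $c(R,M)$ centered at $x^*$, with flat face in $\{x_e=0\}$ and away from the other constraints. By (L3) the fiber has diameter at most $C(R,M)$.

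On almost every such fiber $F$ vanishes on the flat face, so its $L^2$ norm on the half-ball is controlled by its gradient. The Payne--Weinberger inequality controls its variance on the whole fiber. Since the half-ball occupies a fixed fraction of the fiber, $\E[F^2|\cF_B]\le C(R,M)\,\E[|\nabla F|^2|\cF_B]$ on $\Omega_e$.
\end{proof}

\begin{prop}\label{gap}
For all $F\in H^1(Q)$ and all tangent fields $g$,
\[
\Var F\le C\,\E|\nabla F|^2,\qquad \E|g|^2\le C\,\E|\nabla g|^2 .
\]
\end{prop}

\begin{proof}
Let $\lambda$ be the largest eigenvalue of the covariance of $x$, and let $\varepsilon\le1/2$. If $F$ vanishes on $\{x_e=0\}$, we write
\[
\bP(\Omega_e)\,\E F=\E[F1_{\Omega_e}]+\E[(F-\E F)1_{\Omega_e^c}].
\]
Lemma \ref{reach} and Theorem \ref{kls} give
\begin{equation}\label{mean}
(\E F)^2\le8(C_\varepsilon+\varepsilon C_0\lambda)\,\E|\nabla F|^2 .
\end{equation}
If $g$ is tangent, this applies to $F=g_e$. Take $g=g^G$ with $G=\langle\xi,x\rangle$, where $\xi$ is a unit eigenvector for $\lambda$. By \eqref{hs}, $\E g=\lambda\xi$ and $\sum_e\E|\nabla g_e|^2=\lambda$. Summing \eqref{mean} over $e$ gives $\lambda^2\le8(C_\varepsilon+\varepsilon C_0\lambda)\lambda$. For $\varepsilon\le1/(16C_0)$ we obtain $\lambda\le16C_\varepsilon$. Both assertions now follow from Theorem \ref{kls} and \eqref{mean}.
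\end{proof}

From here on $Q=Q_N(s)$, unless otherwise stated. For continuous $F$ let
\[
\rho_e(F):=\lim_{t\downarrow0}t^{-1}\E[F1_{\{x_e\le t\}}].
\]
Then $\rho_e$ is a multiple of the surface measure on $\{x_e=0\}$, and the divergence theorem reads
\begin{equation}\label{div}
\E\dv z=-\sum_e\rho_e(z_e),\qquad z\in W^{1,1}(Q;\V_N).
\end{equation}
The \emph{pressure} $\pi_e$ is the density at $0+$ of the law of $x_e$ given $\cF_{B(e)}$. We have $\pi_{(v,i)}=\tau_v\pi_i$, where $\pi_i$ is a Borel local function which does not depend on $N$ or $s$. By (L1), $t^{-1}\bP(x_e\le t\,|\,\cF_{B(e)})\le1/m_e$. Lemma \ref{negative} and dominated convergence give
\begin{equation}\label{press}
\E\,\pi_e^8\le C,\qquad \rho_e(F)=\E[F\pi_e]\quad\text{for continuous $\cF_{B(e)}$-measurable }F.
\end{equation}

\section{The localization}\label{sec:loc}

A field $g\in H^1(Q;\V_N\oplus\R^3)$ is called \emph{admissible} if $g_e=0$ on $\{x_e=0\}$ for all $e$. The tangent fields are the admissible fields with values in $\V_N$. We want to cut off an admissible field in space and keep the boundary condition. The following fields will correct the error.

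\begin{lemma}\label{element}
There are bounded fields $w^e\in H^1(Q;\V_N)$ such that $w^e_f=1_{\{e=f\}}$ on the facet $\{x_f=0\}$, for all $e,f$. They are covariant under translations, and $w^e$ is a combination of the fields $D1_v$, $v$ a vertex of $e$, with local coefficients independent of $N$ and $s$. Moreover $|\nabla w^e|\le C\kappa_e$, where $\kappa_e\ge1$ is local and covariant, and $\E\kappa_e^p\le C_p$ for all $p<3$.
\end{lemma}

\begin{proof}
Let $\cN$ be the set of rhombi sharing a vertex with $e$, including $e$. For $f\in\cN\setminus\{e\}$, choose a vertex $v$ of $e$ which is not in $f$, and let $y^f=\pm D1_v$ be such that $y^f_e=1$. Then $y^f_f=0$. With $P,P'$ ranging over the two-element subsets of $\cN$, set
\[
p_P:=\frac{\prod_{f\in P}x_f^{-1}}{\sum_{P'}\prod_{f\in P'}x_f^{-1}},\qquad
w^e:=\sum_{f\in\cN\setminus\{e\}}p_{\{e,f\}}\,y^f .
\]
For $f\in\cN$, only the pairs containing $f$ have non-zero weight in the relative interior of the facet $\{x_f=0\}$. For $f\notin\cN$ we have $w^e_f\equiv0$. This gives the boundary values.

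Let $\kappa_e-1$ be the inverse of the third smallest of the numbers $x_f$, $f\in\cN$. By Lemma \ref{density}, $\bP(\kappa_e>t)\le Ct^{-3}$. With $p_f:=\sum_{P\ni f}p_P$,
\[
\Big|\frac{\partial p_P}{\partial x_f}\Big|=\frac{p_P\,|1_{\{f\in P\}}-p_f|}{x_f}\le\frac{1-p_f}{x_f}.
\]
If $x_f$ is not one of the two smallest values, this is at most $\kappa_e$. Otherwise let $x_{f'}$ be the other one. Before normalization, a pair not containing $f$ has weight at most $\kappa_e/x_{f'}$, while $\{f,f'\}$ has weight $1/(x_fx_{f'})$. Hence $1-p_f\le C\kappa_ex_f$.
\end{proof}

Let $R\ge10$ be an integer and let $g$ be admissible. We write
\[
|g|_R^2:=\sum_{e\in\cR(2R)}g_e^2,\qquad |\nabla g|_R^2:=\sum_{e\in\cR(2R)}|\nabla g_e|^2 .
\]
On $\cR(2R)$ we have $g=Du$. We add an affine function to $u$ so that $u$, $d_1u$ and $d_2u$ have mean zero on $B_{R+2}$. Let $\eta_R$ be as in the proof of Lemma \ref{reach}, let $\eta_R(e)$ be its value at the base of $e$, and set
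\[
b_e:=(D(\eta_Ru))_e-\eta_R(e)\,g_e .
\]
The field $b$ is supported in $\cR(R)$ and is a fixed linear function of the restriction of $g$ to $\cR(2R)$. It is bounded by $CR^{-1}$ times the first differences of $u$ near $e$, plus $CR^{-2}|u|$. By \eqref{second} and the discrete Sobolev--Poincar\'e inequality in dimension two,
\begin{equation}\label{sob}
\|b\|_{\ell^p}\le C_pR^{2/p-1}|g|_R,\qquad 2\le p<\infty .
\end{equation}
We define
\begin{equation}\label{Z}
Z_Rg:=D(\eta_Ru)-\sum_eb_ew^e=\eta_Rg+\sum_eb_e(1_e-w^e).
\end{equation}
By the first expression, $Z_Rg$ takes values in $\U(B_{R+1})$. By the second, $(Z_Rg)_f=0$ on $\{x_f=0\}$ for all $f$. From \eqref{sob} with $p=2$ we get, pointwise,
\begin{equation}\label{Zbound}
|Z_Rg|\le C|g|_R,\qquad |\nabla Z_Rg|^2\le C|\nabla g|_R^2+C\sum_e\kappa_e^2b_e^2 .
\end{equation}

Let $\cA$ be the space of smooth local functions with bounded first derivatives. For $a\in\cA$ we write $g\cdot\partial a:=\sum_eg_e\,\partial a/\partial x_e$.

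\begin{lemma}\label{seven}
Let $a$ be a local function of range $r$, and let $R=4(r+5)$. If $a\in\cA$ and $g$ is admissible, then
\begin{equation}\label{local}
|\E[g\cdot\partial a]|\le C_r\|a\|_{L^7}\big(\E|g|_R^2+\E|\nabla g|_R^2\big)^{1/2}.
\end{equation}
If $a\in L^7$ and $\psi:\T_N\to\R$, then
\begin{equation}\label{var}
\Var\Big(\sum_y\psi(y)\,\tau_ya\Big)\le C_r\|a\|_{L^7}^2\sum_y\psi(y)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $Z_Rg=g$ on $\cR(r)$. By \eqref{div}, $\E[g\cdot\partial a]=-\E[a\dv Z_Rg]$. Since $Z_Rg$ takes values in a space of bounded dimension, \eqref{Zbound} gives
\[
|\dv Z_Rg|\le C_r\Big(|\nabla g|_R+|g|_R\sum_{e\in\cR(R)}\kappa_e\Big).
\]
H\"older's inequality with exponents $7$, $2$ and $14/5<3$ proves \eqref{local}.

By density it is enough to prove \eqref{var} for $a\in\cA$. Let $G$ be the sum. By \eqref{hs}, $\Var G=\sum_y\psi(y)\E[g^G\cdot\partial\tau_ya]$. We apply the translates of \eqref{local}, the Cauchy--Schwarz inequality in $y$, and the bound $\E|g^G|^2+\E|\nabla g^G|^2\le C\Var G$ from Proposition \ref{gap}.
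\end{proof}

For large $R$ we need a sharper use of \eqref{Zbound}. H\"older's inequality, \eqref{sob} with $p=10$, and $\kappa_e\ge1$ give
\begin{equation}\label{M}
\sum_e\kappa_e^2b_e^2\le CM_R\,|g|_R^2,\qquad M_R:=R^{-2}\sum_{e\in\cR(R)}\kappa_e^{5/2}.
\end{equation}
Moreover, for some $\varepsilon_R\to0$ independent of $N$,
\begin{equation}\label{lln}
\E M_R\le C,\qquad \E|M_R-\E M_R|\le\varepsilon_R .
\end{equation}
Indeed, \eqref{var} applies to $\min(\kappa_e^{5/2},n)$, and the remainder is uniformly small in $L^1$ when $n$ is large.

\section{The linear response}\label{sec:response}

Consider a sequence $N\to\infty$ and $s_N\in\cS$ along which all finite-dimensional marginals of $x$ converge. Every sequence has such a subsequence. The \emph{local limit} $\mu$ is translation invariant. By Lemma \ref{density}, its marginal on $\cR(r)$ has a density on $\V(r)$.

Let $\nabla_v$ be the derivative in the direction $D1_v$. For $R\ge10$, let $\cC_R^0\subset\cA$ be the span of the functions
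\[
\nabla_v\alpha,\qquad v\in B_{R+1},\quad \alpha\in C_c^\infty\big((0,\infty)^{\cR(2R)}\big),
\]
and let $\cC^0:=\sum_R\cC^0_R$. By \eqref{div}, for such $v$ and $\alpha$ and for smooth $F$,
\begin{equation}\label{ibp}
\E[F\,\nabla_v\alpha]=-\E[\alpha\,\nabla_vF].
\end{equation}

A sequence of admissible fields $g=g^N$ on $Q_N(s_N)$ is called \emph{stationary} if
\[
\sup_{N,e}\E\big[g_e^2+|\nabla g_e|^2\big]<\infty,\qquad
\lim_N\|g_{e+y}-\tau_yg_e\|_{L^2}=0\quad\text{for all fixed }e,y.
\]
It is called \emph{harmonic} if moreover $\E[g\cdot\partial c]\to0$ for all $c\in\cC^0$. The next two lemmas give the examples that we need.

\begin{lemma}\label{ex1}
Let $\sup_N\Var G_N<\infty$ and $\psi(y):=N^{-1}\Psi(y/N)$, with $\Psi\in C^\infty(\T)$. There is a stationary sequence such that
\[
\E[g\cdot\partial a]=\Cov\Big(G_N,\sum_y\psi(y)\tau_ya\Big),\qquad a\in\cA .
\]
It is harmonic if $G_N$ is smooth and $\sup_v\|\nabla_vG_N\|_\infty=o(1/N)$.
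\end{lemma}

\begin{proof}
Set $g_e:=\sum_y\psi(y)\,\tau_{-y}\,g^{G_N}_{e+y}$. This field is tangent, and the formula follows from \eqref{hs}. By the Cauchy--Schwarz inequality and Proposition \ref{gap}, $\|g_e\|_{H^1}\le C\|\psi\|_{\ell^2}(\Var G_N)^{1/2}$. The same bound holds for $g_{e+y}-\tau_yg_e$ with $\psi-\psi(\cdot+y)$ in place of $\psi$, and this tends to $0$ in $\ell^2$. The last assertion follows from \eqref{ibp} and $\|\psi\|_{\ell^1}\le CN$.
\end{proof}

Write $\E_s$ for the expectation on $Q_N(s)$, and $\partial_q$ for the derivative in $s$ in the direction $q\in\R^3$. Define
\[
w(q):=q-\sum_eq_ew^e .
\]
By Lemma \ref{element} this is a stationary sequence of admissible fields. The mean of $\sum_eq_ew^e$ is a constant field which lies in $\V_N$, so it vanishes, and $\E w(q)=q$.

\begin{lemma}\label{ex2}
We have $\partial_q\sigma_N(s)=-\sum_iq_i\E_s\pi_i$. For $a\in\cA$ of range $r$, the map $s\mapsto\E_sa$ is $C^1$ and
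\begin{equation}\label{lip}
|\partial_q\E_sa|\le C_r|q|\,\|a\|_{L^7}.
\end{equation}
For every $q$ there is a harmonic sequence with $\E g=q$ and $\E[g\cdot\partial a]=\partial_q\E_sa|_{s=s_N}$ for all $a\in\cA$.
\end{lemma}

\begin{proof}
The constraints defining $P_N(s)$ have pairwise non-parallel normals. Hence integrals of smooth functions over $P_N(s)$ are $C^1$ in $s$, and the displacement of each facet contributes an integral over that facet. This gives $\partial_q\sigma_N=-N^{-2}\sum_eq_e\rho_e(1)$, which is the first assertion by \eqref{press}. It also gives
\[
\partial_q\E_sa=\E[q\cdot\partial a]+\sum_eq_e\,\rho_e(a-\E a)=\E[w(q)\cdot\partial a]+\Cov(J,a),
\]
where $J:=-\sum_eq_e\dv w^e$. For the second equality we applied \eqref{div} to $(a-\E a)w^e$.

The local functions $j_e:=\dv w^e+\pi_e$ are bounded in $L^2$. Since $w^e\in\U(B(e))$, \eqref{div} and \eqref{press} show that $\E[j_e\,|\,\cF_{B(e)}]=0$. So $j_e$ and $j_f$ are orthogonal when $e$ and $f$ are far apart. Together with \eqref{var} for the pressures, this gives $\Var J\le C|q|^2N^2$.

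Since $J$ is translation invariant, Lemma \ref{ex1} with $G_N=J/N$ and $\Psi=1$ represents $\Cov(J,a)$ by a stationary sequence. Adding $w(q)$ we obtain $g$, with $\|g_e\|_{H^1}\le C|q|$. Then \eqref{lip} follows from \eqref{local}. The choice $a=x_e$ gives $\E g=q$. Finally $g$ is harmonic, because $\E_sc=0$ for all $s$ and all $c\in\cC^0$.
\end{proof}

We come to the main step of the proof.

\begin{prop}\label{response}
There are linear forms $\ell_1,\ell_2,\ell_3$ on $\cA$, depending only on $\mu$, such that for every harmonic sequence and every $a\in\cA$
\[
\E[g\cdot\partial a]-\sum_{j=1}^3\ell_j(a)\,\E g_{(0,j)}\longrightarrow0 .
\]
\end{prop}

\noindent{\it Proof.}
Let $\cC_R$ be the closure of $\cC_R^0$ in $L^2(\mu)$. By \eqref{ibp}, every $c\in\cC_R$ is orthogonal to all local functions in $L^2(\mu)$ which do not depend on the variables in $\cR(R+2)$. Hence, for local $a\in L^2(\mu)$, the sum
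\[
\lla c,a\rra:=\sum_{y\in\Z^2}\mu(c\,\tau_ya)=\lim_{n\to\infty}\frac1{|B_n|}\Cov_\mu\Big(\sum_{y\in B_n}\tau_yc,\sum_{y\in B_n}\tau_ya\Big)
\]
has finitely many non-zero terms, and
\begin{equation}\label{norm}
0\le\lla c,c\rra\le CR^2\mu(c^2),\qquad c\in\cC_R .
\end{equation}
Let $\cH$ be the Hilbert space obtained from $\sum_R\cC_R$ and this form by quotient and completion. By \eqref{norm}, $\cC^0$ is dense in $\cH$. For $a\in\cA$, the bound \eqref{var} passes to $\mu$ and shows that $\lla\cdot,a\rra$ extends continuously to $\cH$. We need the following representation.

\begin{lemma}\label{represent}
Let $g$ be stationary, with $\E g_{(0,j)}\to0$ for $j=1,2,3$. Then there are a subsequence and $c\in\cH$ such that $\E[g\cdot\partial a]\to\lla c,a\rra$ for all $a\in\cA$.
\end{lemma}

\begin{proof}
Along a subsequence, the finite-dimensional marginals of the signed measures $g_e\,d\bP$ converge. Then $\nu(a):=\lim_N\E[g\cdot\partial a]$ exists for all $a\in\cA$. Below, $K$ and $R$ are integers and we extract further subsequences diagonally.

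\smallskip\noindent\emph{Step 1: truncation.} Set
\[
\tilde g:=\min\Big(1,\frac{KR}{|g|_R}\Big)\,g,\qquad z:=Z_R\tilde g .
\]
On $\cR(2R)$, which is all that $Z_R$ uses, $\tilde g$ is the projection of $g$ on a ball. This projection is $1$-Lipschitz and preserves $\V(2R)$ and the boundary conditions. So $|\nabla\tilde g|_R\le|\nabla g|_R$, and $z$ is a tangent field in $H^1$. By Lemma \ref{bochner}, \eqref{Zbound}, \eqref{M} and \eqref{lln},
\[
\E(\dv z)^2\le C\,\E|\nabla g|_R^2+C\,\E|g|_R^2+CK^2R^2\varepsilon_R\le CR^2(1+K^2\varepsilon_R).
\]
Along a subsequence, the marginals on $\cR(2R)$ of the signed measures $-R^{-2}\dv z\,d\bP$ therefore converge to $c_{K,R}\,d\mu$, where $c_{K,R}$ has range $2R$ and
\begin{equation}\label{cKR}
\mu(c_{K,R}^2)\le CR^{-2}(1+K^2\varepsilon_R).
\end{equation}
By \eqref{div} and the moment bounds, for $F\in\cA$ of range $2R$ we have
\begin{equation}\label{cF}
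\mu(c_{K,R}F)=\lim_NR^{-2}\,\E[z\cdot\partial F].
\end{equation}

\smallskip\noindent\emph{Step 2: $c_{K,R}\in\cC_R$.} Let $F\in L^2(\mu)$ have range $2R$ and be orthogonal to $\cC_R$. Let $p$ be the density of the marginal of $\mu$ on the convex set $\V(2R)\cap(0,\infty)^{\cR(2R)}$. On this set, $p$ and $Fp$ have zero distributional derivatives along $\U(B_{R+1})$. So $F$ is $\mu$-a.e.\ a function of $x$ modulo $\U(B_{R+1})$, and it is a limit in $L^2(\mu)$ of functions $F_n\in\cA$ of the same kind. Since $z\in\U(B_{R+1})$, we have $z\cdot\partial F_n=0$. Then \eqref{cF} gives $\mu(c_{K,R}F)=0$, which proves the claim. By \eqref{norm} and \eqref{cKR},
\begin{equation}\label{bounded}
\limsup_{R\to\infty}\lla c_{K,R},c_{K,R}\rra\le C,\qquad\text{with $C$ independent of $K$.}
\end{equation}

\smallskip\noindent\emph{Step 3: the pairing with $a\in\cA$.} Let $\beta_e:=\sum_y\partial(\tau_ya)/\partial x_e$. These functions are bounded, local and covariant. If $R$ is large, every translate of $a$ which depends on a variable in $\cR(R+2)$ has range $2R$. So \eqref{cF} gives
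\[
\lla c_{K,R},a\rra=\lim_NR^{-2}\,\E\langle z,\beta\rangle .
\]
By \eqref{Zbound}, replacing $z$ with $Z_Rg$ changes the right hand side by at most
\[
C_aR^{-1}\,\E(|g|_R-KR)_+\le C_a\frac{\E|g|_R^2}{KR^2}\le\frac{C_a}K .
\]
By \eqref{Z},
\[
\E\langle Z_Rg,\beta\rangle=\sum_e\eta_R(e)\,\E[g_e\beta_e]+\sum_e\E[b_e\beta'_e],\qquad \beta'_e:=\beta_e-\langle w^e,\beta\rangle .
\]
By stationarity, $\sum_i\E[g_{(v,i)}\beta_{(v,i)}]\to\nu(a)$ for each $v$. The first sum thus converges to $\nu(a)\sum_v\eta_R(v)$.

For the second sum, write $b_e=\sum_ft_{ef}g_f$. The coefficients are deterministic, and $\sum_ft_{ef}^2\le CR^{-8/5}$ by \eqref{sob} with $p=10$. Since $g$ is stationary and its mean tends to $0$,
\[
\E[b_e\beta'_e]=\sum_{j=1}^3\Cov\Big(g_{(0,j)},\sum_yt_{e,(y,j)}\,\tau_{-y}\beta'_e\Big)+o(1),\qquad N\to\infty .
\]
Each $\beta'_e$ is a translate of one of three bounded local functions. By \eqref{var}, the covariances are at most $C_aR^{-4/5}$ in absolute value. There are $O(R^2)$ rhombi $e$ to consider, and $R^{-2}\sum_v\eta_R(v)\to1$. Hence
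\[
\limsup_{R\to\infty}\big|\lla c_{K,R},a\rra-\nu(a)\big|\le C_a/K .
\]
By \eqref{bounded} we can take weak limit points in $\cH$, first as $R\to\infty$ and then as $K\to\infty$. This gives $c$.
\end{proof}

\noindent{\it End of the proof of Proposition \ref{response}.}
Let $g$ be harmonic. Passing to a subsequence, assume that $\E g_{(0,j)}\to q_j$. Lemma \ref{represent} applies to $g-w(q)$. Since $w(q)\cdot\partial a$ is local, bounded and $\mu$-a.e.\ continuous, along a further subsequence
\begin{equation}\label{limit}
\E[g\cdot\partial a]\to\mu\big(w(q)\cdot\partial a\big)+\lla c,a\rra,\qquad a\in\cA,
\end{equation}
for some $c\in\cH$. Because $g$ is harmonic,
\[
\lla c,c'\rra=-\mu\big(w(q)\cdot\partial c'\big)\qquad\forall\,c'\in\cC^0 .
\]
This equation involves only $\mu$ and $q$. It has at most one solution $c$, since $\cC^0$ is dense in $\cH$. It has a solution for every $q$, by the same argument applied to the sequence of Lemma \ref{ex2}. So $c$ is linear in $q$, and the limit in \eqref{limit} has the form $\sum_jq_j\ell_j(a)$ with $\ell_j$ depending only on $\mu$. Every subsequence has a further subsequence of this kind, and the proposition follows. \qed

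\section{The surface tension}

We now apply Proposition \ref{response} to the pressures. The marginals of $x$ on $\V(r)$ have uniformly bounded densities and moments, and $\E\pi_i^8\le C$. By truncation and mollification we can therefore choose $a_{i,n}\in\cA$, of a fixed range, such that
\begin{equation}\label{approx}
\lim_{n\to\infty}\ \sup_{N,\,s\in\cS}\|a_{i,n}-\pi_i\|_{L^7}=0 .
\end{equation}

\begin{prop}\label{tension}
The function $\sigma$ is $C^2$ on $(0,\infty)^3$ and $A=\Hess\sigma(s)$ is positive definite. If $s_N\to s$, then for every local limit $\mu$
\begin{equation}\label{Aij}
A_{ij}=-\lim_{n\to\infty}\ell_j(a_{i,n}).
\end{equation}
\end{prop}

\begin{proof}
We may suppose that $s$ is interior to $\cS$. By \eqref{lip} and \eqref{approx}, the derivatives of $s\mapsto\E_sa_{i,n}$ converge as $n\to\infty$, uniformly in $s$ and $N$. By Lemma \ref{ex2}, $\sigma_N$ is then $C^2$ on $\cS$, with Hessian bounded uniformly in $N$.

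Lemma \ref{ex2} and Proposition \ref{response} give $\partial_{s_j}\E_sa|_{s=s_N}\to\ell_j(a)$ for $a\in\cA$. Exchanging the limits in $n$ and $N$, we see that $\Hess\sigma_N(s_N)$ converges to the right hand side of \eqref{Aij}, which depends only on $\mu$. If $s'_N-s_N\to0$, then by \eqref{lip} the sequence $s'_N$ has the same local limit, so that $\Hess\sigma_N(s_N')-\Hess\sigma_N(s_N)\to0$. Since every sequence has a subsequence with a local limit, the functions $\Hess\sigma_N$ are equicontinuous. By \eqref{sigma} and the Arzel\`a--Ascoli theorem, $\sigma$ is $C^2$ and $\sigma_N\to\sigma$ locally in $C^2$. This proves \eqref{Aij}.

By scaling, $\sigma(ts)=\sigma(s)-\log t$. Hence $As=-\nabla\sigma(s)$ and $s\cdot As=1$. It remains to prove that $q\cdot Aq>0$ for a unit vector $q$ orthogonal to $\nabla\sigma(s)$, since such vectors are $A$-orthogonal to $s$.

Choose unit vectors $q_N\to q$ orthogonal to $\nabla\sigma_N(s)$, and let $I=\{s+tq_N:|t|\le t_0\}\subset\cS$. On $Q_N(I)$, the variable $Nt=N^{-1}\langle x-s,q_N\rangle$ is $1$-Lipschitz. Its variance is bounded by Proposition \ref{gap}. Its density at $y$, for $|y|\le Nt_0$, is proportional to
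\[
\exp\big(-N^2[\sigma_N(s+yq_N/N)-\sigma_N(s)]\big).
\]
This expression is at most $1$ and tends to $\exp(-y^2q\cdot Aq/2)$. If $q\cdot Aq=0$, the density tends to $0$ uniformly, which contradicts the variance bound.
\end{proof}

From now on $s_N=s$. We obtain a static Boltzmann--Gibbs principle.

\begin{prop}\label{bg}
Let $G_N$ be smooth, with $\sup_N\Var G_N<\infty$ and $\sup_v\|\nabla_vG_N\|_\infty=o(1/N)$. For $\Psi\in C^\infty(\T)$ and $i=1,2,3$,
\[
\Cov\Big(G_N,\ \frac1N\sum_v\Psi(v/N)\Big[\pi_{(v,i)}+\sum_jA_{ij}\,x_{(v,j)}\Big]\Big)\longrightarrow0 .
\]
\end{prop}

\begin{proof}
It is enough to argue along a subsequence with a local limit. By Lemma \ref{ex1} and Proposition \ref{response}, the statement holds with the bracket replaced by $\tau_va_{i,n}-\sum_j\ell_j(a_{i,n})x_{(v,j)}$. By \eqref{var}, \eqref{approx} and \eqref{Aij}, the error made in this replacement tends to $0$ as $n\to\infty$, uniformly in $N$.
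\end{proof}

\section{The rescaling}

Let $H_N\subset H$ be the space of mean-zero functions which are constant on the squares $(v+[0,1)^2)/N$. The orthogonal projections on $H_N$ converge strongly to the identity, and
\begin{equation}\label{scale}
\|\Lambda_Nh\|_H^2=N^{-4}\sum_vh(v)^2 .
\end{equation}
Let $h$ be uniform in $P_N(s)$ and let $\gamma_N$ be the law of $\Lambda_Nh$. It is log-concave, and its support has affine hull $H_N$.

\begin{lemma}\label{tight}
The laws of $\widetilde\Lambda_Nh$ are tight in $C(\T)$, $\E\|\Lambda_Nh\|_H^2\le C$, and $\|\widetilde\Lambda_Nh-\Lambda_Nh\|_\infty\to0$ in probability.
\end{lemma}

\begin{proof}
Write $u(v)=\sum_k\hat u_ke^{2\pi{\rm i}k\cdot v/N}$, with $k\in(-N/2,N/2]^2$. By \eqref{second}, $|Du|^2\ge cN^{-2}\sum_k|k|^4|\hat u_k|^2$. With $\delta:=|v-v'|/N$, the Cauchy--Schwarz inequality gives
\[
N^{-2}(u(v)-u(v'))^2\le C|Du|^2\sum_{k\ne0}\frac{\min(1,|k|\delta)^2}{|k|^4}\le C\delta\,|Du|^2 .
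\]
By translation invariance $\E h(v)=0$. So Proposition \ref{gap} and (L2) yield
\[
\E\big|N^{-1}(h(v)-h(v'))\big|^p\le C_p\,\delta^{p/2},\qquad p\ge1 .
\]
Since $\sum_vh(v)=0$, the assertions follow from this bound and Kolmogorov's criterion.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{static}}

\subsection{Proof of Theorem \ref{static}}
Let $\chi$ be a real trigonometric polynomial with mean zero, and set
\[
\varphi:=L^{-1}\chi,\qquad X_N:=N^{-3}\sum_v\chi(v/N)\,h(v).
\]
By Lemma \ref{tight}, $X_N$ is bounded in $L^2$ and $X_N-\langle\chi,\Lambda_Nh\rangle_H\to0$ in $L^2$. By the same lemma, it is enough to prove that $X_N$ converges to a centered Gaussian variable with variance $\langle\chi,\varphi\rangle_H$.

Fix $t\in\R$ and let $G:=e^{{\rm i}tX_N}$, a smooth function on $s+\V_N$ with $|\nabla_vG|\le CN^{-3}$. Covariances are extended to complex functions by bilinearity. Let $z:=D(N\varphi(\cdot/N))\in\V_N$, so that
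\begin{equation}\label{zphi}
z_{(v,i)}=N^{-1}\cD_i\varphi(v/N)+O(N^{-2}).
\end{equation}
Riemann sums of trigonometric polynomials are exact for large $N$. So \eqref{div}, applied to the field $Gz$, gives
\begin{equation}\label{ward}
{\rm i}t\,\langle\chi,\varphi\rangle_H\,\E G=-\sum_ez_e\,\rho_e(G).
\end{equation}

We replace the facet measures by pressures. Let $\Pi_e$ be the orthogonal projection on $\U(B(e))$ and let $G_e(x):=G(x-\Pi_ex)$. Let $S_e$ be the sum of $x_f$ over the rhombi $f$ touching $B(e)$. Both $G_e$ and $S_e$ are $\cF_{B(e)}$-measurable, the second because $\sum_f(D1_v)_f=0$. Moreover $|G-G_e|\le CN^{-3}S_e$. By \eqref{press},
\[
|\rho_e(G)-\E[G\pi_e]|\le CN^{-3}\,\E[S_e\pi_e]\le CN^{-3}.
\]
We have $\sum_e|z_e|\le CN$, and $\sum_ez_e\E\pi_e=0$ since $z$ is orthogonal to the constant fields. By \eqref{zphi} and \eqref{var}, the right hand side of \eqref{ward} is therefore
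\[
-\Cov\Big(G,\ \frac1N\sum_{v,i}\cD_i\varphi(v/N)\,\pi_{(v,i)}\Big)+o(1).
\]
By Proposition \ref{bg}, this equals
\[
\E\Big[G\ \frac1N\sum_{v,i,j}A_{ij}\,\cD_i\varphi(v/N)\,D_jh(v)\Big]+o(1)=\E[G\,X_N]+o(1).
\]
In the last step we summed by parts and used $L\varphi=\chi$ and $\E\|\Lambda_Nh\|_H^2\le C$.

Hence $f_N(t):=\E e^{{\rm i}tX_N}$ satisfies $f_N'(t)+t\langle\chi,\varphi\rangle_Hf_N(t)\to0$ for each $t$. This expression is bounded on compact sets uniformly in $N$, and $f_N(0)=1$. By dominated convergence, $f_N(t)\to\exp(-t^2\langle\chi,\varphi\rangle_H/2)$. \qed

\subsection{The limit equation}
By Proposition \ref{tension}, the eigenvalue of $L$ at the frequency $k\ne0$ is comparable to $|k|^4$. So $L^{-1}$ is injective and of trace class, and $\gamma$ is a log-concave measure with support $H$. The Ornstein--Uhlenbeck process \eqref{spde} is associated with the closure of $\int\|\nabla F\|_H^2\,d\gamma$, see \cite{DZ}, and it depends continuously on $u_0$. It is therefore the Markov family which Theorem \ref{asz}(a) associates with $\gamma$.

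\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{micro} and \eqref{scale}, $\Phi^N$ is the Markov process associated with $\gamma_N$ and with the norm of $H$ on $H_N$. By Theorem \ref{static}, $\gamma_N\to\gamma$ weakly in $H$. All the assumptions of Theorem \ref{asz}(b) hold, and its conclusion is the statement of Theorem \ref{main}. \qed

\end{document}
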